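# The subspace theorem for classical functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $y_1,\dots,y_n$ be Laurent series in characteristic zero, linearly independent over $k(x)$. Suppose that they are obtained from rational functions by repeatedly solving algebraic equations, solving linear differential equations and substituting into abelian functions. We prove that
$$\operatorname{ord}(P_1y_1+\dots+P_ny_n)\le(1+\varepsilon)(\deg P_1+\dots+\deg P_n)+c(\varepsilon)$$
for all nonzero polynomials $P_i$. More generally, Schmidt's subspace theorem over function fields holds for linear forms with such coefficients. This solves Kolchin's approximation problem, in every dimension, for the classical functions of Painlevé and Umemura.

---

Let $k$ be an algebraically closed field of characteristic zero, and let $y_1,\dots,y_n\in k((x))$ be linearly independent over $k(x)$. Linear algebra gives polynomials $P_i$ of degrees at most $d_i$, not all zero, such that $\sum P_iy_i$ vanishes to order at least $\sum d_i-O(1)$. For arbitrary series the order can be much larger. For solutions of algebraic differential equations, Kolchin [5] proved an analogue of Liouville's inequality and raised the question of an analogue of Roth's theorem.

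For algebraic series, Roth's theorem is due to Uchiyama [13], and Wang [15] gave an effective subspace theorem. When the $k(x)$-span of the $y_i$ is stable under $d/dx$, Shidlovskii's lemma [10] bounds the order by $n\max d_i+O(1)$. For arbitrary solutions of linear differential equations over $k(x)$, the bound $(n+\varepsilon)\max d_i+O(1)$ was obtained by D. V. and G. V. Chudnovsky [2] and by Osgood [7]. For nonlinear equations, multiplicity estimates such as Nesterenko's [6] give, under suitable hypotheses, a bound linear in $\max d_i$, with a coefficient that depends on the equation.

In arbitrary dimension and with unequal degrees, Kolchin's problem takes the following form.

**Conjecture K.** *If the $y_i$ satisfy algebraic differential equations, then for every $\varepsilon>0$ there is a constant $c$ such that*
$$\operatorname{ord}\sum P_iy_i\le(1+\varepsilon)\sum\deg P_i+c$$
*for all nonzero $P_1,\dots,P_n\in k[x]$.*

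As far as I know, the published results with the sharp exponent stop at quotients of solutions of linear equations over $k(x)$. They do not cover $1,e^{e^x},e^{2e^x}$, for example.

Let $K$ be the function field of a smooth projective curve over $k$, and let $D$ be a nonzero $k$-derivation of $K$. It extends to each completion $K_v$.

**Definition.** An extension of differential fields $C\subset E$ is *proper* if $E$ is the function field of a projective variety over $C$ whose structure sheaf is stable under $D$. An element of $K_v$ is *classical* if it lies in a finite tower of proper extensions $K=C_0\subset\dots\subset C_m\subset K_v$.

Proper extensions are the extensions without movable singularities (cf. [1]). The classical series form a differential field. It contains every solution in $K_v$ of an algebraic equation, or of a linear differential equation, with classical coefficients. It is also stable under substitution into abelian functions. These are the operations of Painlevé and Umemura [14]. Examples are $e^{e^x}$, $(1+x)^x$, $\tan(\sin x)$, $J_0(e^x)$, $\wp(e^x)$ and the Mathieu functions.

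**0.1. Theorem.** *Conjecture K holds when $y_1,\dots,y_n$ are classical.*

We prove a stronger statement. For $0\ne P\in K^n$, put $v(P)=\min_iv(P_i)$ and $h(P)=-\sum_vv(P)$.

**0.2. Theorem.** *Let $S$ be a finite set of places of $K$. For $v\in S$, let $L_{v,1},\dots,L_{v,n}$ be independent linear forms in $n$ variables whose coefficients are classical elements of $K_v$. For every $\varepsilon>0$ there are a constant $c$ and finitely many proper subspaces of $K^n$ outside which*
$$\sum_{v\in S}\sum_{i=1}^n\big(v(L_{v,i}(P))-v(P)\big)\le(n+\varepsilon)h(P)+c .$$

In particular, we obtain the best coefficient in the multiplicity estimate for polynomials of fixed degree.

**0.3. Corollary.** *Let $f_1,\dots,f_m\in k((x))$ be classical and algebraically independent over $k(x)$, and fix $d$ and $\varepsilon>0$. Every nonzero $Q\in k[x,Y_1,\dots,Y_m]$ of degree at most $d$ in $Y$ satisfies*
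$$\operatorname{ord}Q(x,f_1,\dots,f_m)\le\Big(\tbinom{m+d}{m}+\varepsilon\Big)\deg_xQ+c,$$
*with $c$ independent of $Q$.*

**Remarks.** 1) Conjecture K is not proved here for other differentially algebraic series, such as the Painlevé transcendents. Properness is needed only for the Liouville inequality of 3.2. Elsewhere it suffices that the coefficients be differentially algebraic.

2) The proof does not give an effective value of $c$.

Here is the idea of the proof. In the linear case one builds a Wronskian which is a rational function, and compares its degree with its number of zeros. In a tower this Wronskian is no longer rational. We first show that a counterexample gives approximations which themselves satisfy differential equations of bounded order and degree. In the limit, they generate a field of finite transcendence degree. Over that field, Wronskians give a Liouville inequality with a poor constant, one step of the tower at a time. A dimension count involving many independent conjugates of the coefficients then replaces this constant by the sharp one.

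Section 1 contains the elementary properties of classical series and the deduction of 0.1 and 0.3 from 0.2. Section 2 collects the tools. Section 3 treats points with differentially algebraic coordinates, and Section 4 reduces the general case to that one.

## 1. Classical series

### 1.1. Proper extensions

Let $C\subset\Omega$ be differential fields. Let $X$ be a projective $C$-scheme with a derivation of $\mathcal O_X$ extending $D$. Suppose that $y\in X(\Omega)$ is horizontal, meaning that evaluation at $y$ commutes with the derivations. Then the ideal of the closure of $y$ is stable under the derivation, so $C(y)/C$ is proper.

For a linear system, take $X=\mathbb P^d_C$ with the derivation acting linearly on homogeneous coordinates. For abelian functions of $u_1,\dots,u_g\in C$, take a constant abelian variety with the derivation $D+\sum (Du_i)\xi_i$, where the $\xi_i$ are the invariant vector fields. Finite extensions are clearly proper.

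The same observation shows that if $E/C$ is proper and $C\subset C_1$, all inside one differential field, then $C_1E/C_1$ is proper. Towers can therefore be concatenated, and finitely many classical elements lie in a single tower. Taking for $C_1$ the algebraic closure of $C$ in $E$, we may also refine a tower so that each step is either finite, or proper and regular.

### 1.2. Deduction of 0.1 and 0.3

We prove 0.1 by induction on $n$, the case $n=1$ being trivial. We may assume the $P_i$ coprime, so that $h(P)=d=\max\deg P_i$. Take the forms $\sum y_iX_i,X_2,\dots,X_n$ at $0$, and the coordinate forms at $\infty$. Outside finitely many hyperplanes, 0.2 gives
$$\operatorname{ord}\sum P_iy_i+\sum(d-\deg P_i)\le(n+\varepsilon)d+c,$$
which suffices. On a hyperplane, say $P_n=\sum_{i<n}a_iP_i$, apply the induction hypothesis to the series $y_i+a_iy_n$.

Corollary 0.3 follows by applying 0.1 to the monomials in the $f_i$ that occur in $Q$.

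### 1.3. Reduction to regular extensions

Let $C_v$ be the top of a tower containing the coefficients of the $L_{v,i}$. Choose a finite Galois extension $\tilde K/K$ containing a copy of the algebraic closure of $K$ in each $C_v$. For $\tilde v\mid v$, the field $\tilde KC_v\subset\tilde K_{\tilde v}$ is regular over $\tilde K$, and it is the top of a tower by 1.1.

On passing to $\tilde K$ and to all places above $S$, the left side of 0.2 and the height are both multiplied by $[\tilde K:K]$. A proper subspace of $\tilde K^n$ meets $K^n$ in a proper subspace. So **we assume from now on that each $C_v/K$ is regular.**

## 2. Preliminaries

### 2.1. A lemma on conjugate valuations

Let $E/C$ be a regular field extension. Let $R=\bigoplus_{N\ge0}R_N$ be a graded $C$-domain whose fraction field has transcendence degree at most $s+1$. Let $o$ be a valuation on the homogeneous elements of $R\otimes_CE$, trivial on $E$, such that
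$$0\le o(f)\le bN\qquad(0\neq f\in R_N\otimes E).\tag{1}$$

Let $U$ be a $C$-vector space and $f\in R_M\otimes E^{\otimes q}\otimes U$. For $1\le j\le q$, expand $f$ in a $C$-basis of the product of the factors other than $R_M$ and the $j$-th copy of $E$. Let $o_j(f)$ be the least value of $o$ on the coefficients. Define $o_0(f)$ in the same way, by expanding in a basis of $E^{\otimes q}\otimes U$. These numbers do not depend on the bases.

**2.1.1. Lemma.** *For every $\varepsilon>0$ there is an integer $q$ such that, for all $M\ge1$ and all nonzero $f\in R_M\otimes E^{\otimes q}\otimes U$,*
$$\min_{1\le j\le q}o_j(f)\le o_0(f)+\varepsilon M .$$

*Proof.* Choose an integer $a\ge\max(1,b/\varepsilon)$ and put $q=(a+1)^s$. Expand $f$ in a basis of $U$ and keep a component on which $o_0$ is minimal. This reduces us to $U=C$.

Suppose that $f$ violates the inequality. Put $B=E^{\otimes(q+1)}$. For $1\le i\le q+1$, let $f_i\in R_M\otimes B$ be the copy of $f$ that uses all factors except the $i$-th. Then
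$$o_i(f_i)=o_0(f),\qquad o_i(f_l)>o_0(f)+\varepsilon M\quad(l\ne i).$$
Each $o_i$ is multiplicative. Indeed, its associated graded ring is $\operatorname{gr}_o(R\otimes E)\otimes_CE^{\otimes q}$, which is a domain because $E/C$ is regular.

Choose $A\subset R_M$ of finite dimension with $f\in A\otimes E^{\otimes q}$. Write $A^r$ for the span of the products of $r\ge 1$ elements of $A$. Consider a relation $\sum_lf_l^{ar}g_l=0$ with $g_l\in A^r\otimes B$. If $g_i\ne0$, then (1) gives, for every $l\ne i$,
$$o_i(f_i^{ar}g_i)\le ar\,o_0(f)+bMr<o_i(f_l^{ar}g_l).$$
This is impossible, so all the $g_i$ vanish. Comparing ranks over $B$, we get
$$(q+1)\dim A^r\le\dim A^{(a+1)r}.$$
For large $r$, $\dim A^r$ is a polynomial in $r$ of degree at most $s$. Hence $q+1\le(a+1)^s$, a contradiction. □

### 2.2. Two lemmas on Wronskians

Let $B$ be a differential field. We call $Q\in B\{X_1,\dots,X_n\}$ *homogeneous of degree $M$* if $Q(\tau X)=\tau^MQ(X)$ for a differential indeterminate $\tau$.

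A *frame* over $B$ is a basis $L_1,\dots,L_n$ of the linear forms, together with real weights $c_i\ge0$. Its mean is $\bar c=\frac1n\sum c_i$. Write $Q$ as a polynomial in the $D^r(L_i(X))$, and give each such variable the weight $c_i$. The least weight of a monomial that occurs is the *weight* of $Q$ for the frame.

Suppose that $Q=\sum\beta_aQ_a$, where the $Q_a$ have coefficients in a differential subfield $C$ and the $\beta_a$ are linearly independent over $C$. If $Q$ is homogeneous, so are the $Q_a$. For a frame defined over $C$, the weight of $Q$ is the least of the weights of the $Q_a$.

The first lemma is the device of Osgood [7] and Steinmetz [11]; see also [2].

**2.2.1. Lemma.** *Given finitely many frames over $B$ and $\varepsilon>0$, there is a homogeneous $Q\in B\{X\}$, of some degree $M\geq1$, with the following properties.*

1. *For each frame, the weight of $Q$ is at least $M(\bar c-\varepsilon)$.*
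2. *Let $\Omega\supset B$ be a differential field with constants $\kappa$. If $P_1,\dots,P_n\in\Omega$ are linearly independent over $\kappa B$, then $Q(P)\ne0$.*

*Proof.* Let $\Lambda$ be the span, over the constants of $B$, of $1$ and the coefficients of all the frames. Since $\dim\Lambda^N$ grows polynomially, we can choose $N$ so that the ratio of $u'=\dim\Lambda^N$ to $u=\dim\Lambda^{N+1}$ is as close to $1$ as we like. Let $(\lambda_a)$ be a basis of $\Lambda^{N+1}$, and let $Q$ be the Wronskian of the $M=nu$ expressions $\lambda_aX_i$. It is homogeneous of degree $M$. The $\lambda_a$ remain independent over $\kappa$, so the Wronskian criterion gives (2).

Let $(\lambda'_a)$ be a basis of $\Lambda^N$. For each frame, the $nu'$ forms $\lambda'_aL_i(X)$ are independent over the constants and lie in the span of the $\lambda_aX_i$. Complete them to a basis of this span. The change of basis multiplies $Q$ by a nonzero constant. The column of $\lambda_a'L_i(X)$ has weight at least $c_i$, and the remaining columns have nonnegative weight. So $Q$ has weight at least $u'\sum c_i=M\bar c\,u'/u$. □

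**2.2.2. Lemma.** *Let $E/C$ be proper and regular. Fix a frame over $E$ and $\varepsilon>0$. There is an integer $q$ with the following property. Let $B=\operatorname{Frac}(E^{\otimes q})$, and let $Q\in B\{X\}$ be homogeneous of degree $M\ge1$, of weight at least $\omega$ for each of the $q$ copies of the frame. Write $Q=\sum\beta_aQ_a$, with $Q_a\in C\{X\}$ and the $\beta_a$ independent over $C$. Then each $Q_a$ has weight at least $\omega-\varepsilon M$.*

*Proof.* We may assume that $\gamma=\max c_i>0$ and that $\beta_a\in E^{\otimes q}$. Let $Y\subset\mathbb P^d_C$ be a model of $E$ whose structure sheaf is stable under $D$. Let $g\in GL_n(E)$ be the inverse of the matrix of the frame, and write
$$Q(gZ)=\sum_\alpha\varphi_\alpha Z^\alpha,\qquad\varphi_\alpha\in E\otimes_CB,$$
where $Z^\alpha$ runs over the differential monomials. We must show that $\varphi_\alpha=0$ when $Z^\alpha$ has weight less than $\omega-\varepsilon M$.

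We first bound the degree of $\varphi_\alpha$. Choose $e\ge1$ and a nonzero section $\sigma$ of $\mathcal O_Y(e)$ such that the entries of $\sigma g$ are global sections. On the chart $x_l\ne0$, the matrix $\sigma x_l^{-e}g$ and all its derivatives are regular. By homogeneity, $(\sigma x_l^{-e})^M\varphi_\alpha$ is regular there. So $\sigma^M\varphi_\alpha$ is a global section of $\mathcal O(eM)$ on $Y_B$.

Next we count its zeros. The $j$-th copy of $E$ defines a smooth point $y_j\in Y(B)$, whose maximal ideal $\mathfrak m_j$ is stable under $D$. We have $g=g(y_j)(1+u)$, where the entries of $u$ lie in $\mathfrak m_j$. All monomials of $Q(g(y_j)Z)$ have weight at least $\omega$. When $Z$ is replaced by $(1+u)Z$, each factor which is altered contributes an element of $\mathfrak m_j$ and lowers the weight by at most $\gamma$. For the $\alpha$ under consideration, $\varphi_\alpha$ therefore has multiplicity greater than $\varepsilon M/\gamma$ at every $y_j$.

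Apply 2.1.1 to $R=\bigoplus H^0(Y,\mathcal O(N))$, with $o$ the multiplicity at the tautological point of $Y(E)$. Condition (1) holds with $b=\deg Y$. Here $o_0=0$, and $o_j$ is the multiplicity at $y_j$. The integer $q$ attached to $\varepsilon/(e\gamma)$ forces $\varphi_\alpha=0$. □

### 2.3. Filtered spaces and exterior powers

Let $V$ be a finite-dimensional space over a field $C$ of characteristic zero. For each $v\in S$, suppose given a decreasing real filtration on $V\otimes E_v$, where $E_v$ is an extension of $C$. The degree of a filtration is the sum of the weights of an adapted basis. Subspaces, quotients and exterior powers inherit filtrations.

The *slope* $\mu(V)$ is the sum over $v$ of the degrees, divided by $\dim V$. We call $V$ *semistable* if no $C$-subspace has larger slope.

The next statement is a form of the tensor product theorem of Faltings and Wüstholz [3]. Since our extensions are transcendental, we recall the argument of Totaro [12].

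**2.3.1. Proposition.** *If $V$ is semistable of slope $\mu$, every nonzero quotient of $\bigwedge^jV$ has slope at least $j\mu$.*

*Proof.* Since $\bigwedge^jV$ has slope $j\mu$, it suffices to show that a subspace $U\ne0$ has slope at most $j\mu$. Embed the $E_v$ in an algebraically closed field $\Omega$. Shift the given filtrations to obtain filtrations $\beta_v$ of $V_\Omega$ of degree zero.

For any filtration $\beta$ of $V_\Omega$ of degree zero, let $\phi(\beta)$ be the induced degree of $U_\Omega$. In an adapted basis with weights $b=(b_i)$, the number $\phi(\beta)$ is the minimum of linear forms in $b$ indexed by the nonzero Plücker coordinates of $U$. Only finitely many such concave functions occur. Hence $\phi(\beta)-\frac12|b|^2$ attains its maximum at some filtration $\alpha$.

Any two filtrations have a common adapted basis, so $\alpha$ is unique by strict concavity. It is then invariant under $\operatorname{Aut}(\Omega/C)$, hence defined over $C$.

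Take a basis adapted to both $\alpha$ and $\beta$, with weights $a$ and $b$. For $t>0$ we have $\phi(a+tb)\ge\phi(a)+t\phi(b)$. Letting $t\to0$ and using maximality, we obtain
$$\phi(\beta)\le\sum a_ib_i=\int_{\mathbb R}\deg_\beta(\alpha^{\ge t})\,dt .$$
Semistability gives $\sum_v\deg_{\beta_v}(\alpha^{\ge t})\le0$ for every $t$. Thus $\sum_v\phi(\beta_v)\le0$, as required. □

### 2.4. Passage to the limit

Fix an ultrafilter on a set of indices $\iota$, and real numbers $T=(T_\iota)$ tending to infinity along it. Limits, bounds and the symbol $o(T)$ refer to this ultrafilter. We usually omit $\iota$.

For a field $B\supset k$, let $B^*$ be its ultrapower, and put $B'=k^*B\subset B^*$. For every extension $B_1\subset B_2$, the fields $B_1^*$ and $B_2$ are linearly disjoint over $B_1$. It follows that $B'=\operatorname{Frac}(k^*\otimes_kB)$, and that $K^*\otimes_{K'}B'$ embeds in $B^*$ when $B\supset K$. The operation $B\mapsto B'$ preserves finite, regular and proper extensions. It commutes with forming the fraction field of a tensor product of regular extensions.

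Each element of $K'$ is represented by a family of bounded height. Each nonzero element of $C'_v$ is represented by a family of bounded valuation, because $v$ takes finitely many values on a finite-dimensional $k$-subspace of $K_v$.

**2.4.1. Lemma.** *Let $B\supset K$ be a differential field, and let $Q\in B'\{X\}$ be given by Lemma 2.2.1. If $P_1,\dots,P_n\in K^*$ are linearly independent over $K'$, then $Q(P)\ne0$ in $K^*\otimes_{K'}B'$.*

*Proof.* Let $\kappa$ be the field of constants of $B$, so that $\kappa^*$ is that of $B^*$. Constants are linearly disjoint from a differential subfield over the constants of that subfield. So $K^*$ and $\kappa^*$ are linearly disjoint over $k^*$, and the $P_i$ are independent over $\kappa^*K$.

Next, $(\kappa K)^*$ and $B$ are linearly disjoint over $\kappa K$. Hence $(\kappa K)^*$ and $\kappa^*B$ are linearly disjoint over $\kappa^*K$, and the $P_i$ are independent over $\kappa^*B$. Now apply 2.2.1(2) with $\Omega=B^*$. □

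## 3. The case of a differentially algebraic point

Let $\Pi$ be a nonzero vector with coordinates in $K^*$, such that $H=\lim h(\Pi)/T$ is finite. In this section **we assume that the ratios of its coordinates are differentially algebraic over $K'$.** Let $W$ be the $K'$-span of the coordinates, and put $m=\dim W$.

**3.0.1. Proposition.** *If $(f_{v,i})_{i\le m}$ is a basis of $W\otimes_{K'} C_v'$ for each $v\in S$, then*
$$\frac1m\sum_{v\in S}\sum_{i=1}^m\lim\frac{v(f_{v,i})-v(\Pi)}T\le H .$$

The statement is invariant under scaling, so we take one coordinate of $\Pi$ equal to $1$. The coordinates then generate a differential field $F$ of finite transcendence degree $s$ over $K'$.

### 3.1. The graded ring of the point

Let $R_N$ be the set of $f\in F$ such that
$$\sum_v\max\big(0,\,Nv(\Pi)-v(f)\big)=o(T),$$
where the sum runs over all places. It is a $K'$-vector space. We have $R_NR_{N'}\subset R_{N+N'}$ and $W\subset R_1$.

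For $v\in S$ and $f\in R_N\otimes C'_v$, put
$$o_v(f)=\lim\frac{v(f)-Nv(\Pi)}T\in[0,\infty].$$
The product formula gives
$$\sum_{v\in S}o_v(f)\le NH\qquad(0\ne f\in R_N).\tag{2}$$

Let $P=(P_1,\dots,P_n)\in R_N^n$ be nonzero, and let $Q\in K'\{X\}$ be homogeneous of degree $M$. Then $Q(P)\in R_{MN}$. Indeed, at each place $v$ choose $\tau$ with $v(\tau)=v(P)$, and write $Q(P)=\tau^MQ(P/\tau)$. A pole of $Q(P/\tau)$ at $v$ can come only from the coefficients of $Q$ or from a pole of $D$. The sum over $v$ of the orders of these poles is bounded.

By linearity, if $Q$ has coefficients in a differential extension $B$ of $K'$, then $Q(P)\in R_{MN}\otimes B$.

Finally, let $(L_i,c_i)$ be a frame over $C'_v$ such that $o_v(L_i(P))\ge c_i$. Differentiation lowers $v$ by a bounded amount. So every homogeneous $Q\in C'_v\{X\}$ satisfies
$$o_v(Q(P))\ge\text{weight of }Q.\tag{3}$$

### 3.2. A Liouville inequality**3.2.1. Lemma.** *For each $v\in S$ there is a constant $b$ such that $o_v(f)\le bN$ for all $N$ and all nonzero $f\in R_N\otimes C'_v$.*

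*Proof.* We go up the tower. Over $K'$ the assertion follows from (2). Suppose that it holds over $C'$ with constant $b$, and let $C\subset E$ be the next step. Take a nonzero $f\in R_N\otimes E'$.

Suppose first that $E/C$ has finite degree $d$. The norm of $f$ is a nonzero element of $R_{dN}\otimes C'$. By Cayley–Hamilton, it equals $fg$ with $g\in R_{(d-1)N}\otimes E'$. Hence $o_v(f)\le bdN$.

Now suppose that $E/C$ is proper and regular. Let $\lambda$ be a real number with $0<\lambda\le o_v(f)$. Choose a finite-dimensional $A\subset R_N$ with $f\in A\otimes E'$. For large $r$ we have
$$\dim A^r\ge2^{-s-1}\dim A^{2r}.$$
Fix such an $r$, and let $P$ be a $K'$-basis of $A^{2r}$. Complete a basis of $f^r(A^r\otimes E')$ to a basis of $A^{2r}\otimes E'$. Give weight $r\lambda$ to the first vectors and weight $0$ to the others. This defines a frame over $E'$ with
$$o_v(L_i(P))\ge c_i,\qquad\bar c\ge2^{-s-1}r\lambda .$$

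Take $\varepsilon=\bar c/4$, and let $q$ be given by 2.2.2 for $E'/C'$. Apply 2.2.1 to the $q$ copies of the frame over $B'$, where $B=\operatorname{Frac}(E^{\otimes_Cq})$. We obtain a homogeneous $Q$ of some degree $M$, and $Q(P)\ne0$ by 2.4.1.

Some component $Q_a\in C'\{X\}$ of $Q$ therefore does not vanish at $P$. By 2.2.2, it has weight at least $M\bar c/2$. Since $Q_a(P)\in R_{2rNM}\otimes C'$, inequality (3) and the induction hypothesis give
$$M\bar c/2\le2rNMb.$$
Thus $\lambda\le2^{s+3}bN$. □

### 3.3. The sharp constant

We now prove 3.0.1. Let $P$ be a basis of $W$. The $f_{v,i}$ define a frame over $C'_v$. We give it the weights $o_v(f_{v,i})$, which are finite by 3.2.1, and denote their mean by $\bar c_v$.

Fix $\varepsilon>0$. By 3.2.1, Lemma 2.1.1 applies to $R=\bigoplus R_N$, the regular extension $C'_v/K'$ and the valuation $o_v$. Using a common constant $b$, we get one integer $q$ for all $v\in S$.

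Let $B$ be the fraction field of $\bigotimes_{v\in S}C_v^{\otimes q}$, with tensor products over $K$. Apply 2.2.1 to the $q|S|$ copies of our frames over $B'$. After clearing denominators, the resulting $Q$, of degree $M$, has its coefficients in $\bigotimes_v(C'_v)^{\otimes q}$. By 2.4.1,
$$0\ne f=Q(P)\in R_M\otimes\bigotimes_v(C'_v)^{\otimes q}.$$

Fix $v$ and $j$, and expand $Q$ in a basis of the product of the factors other than the $j$-th copy of $C'_v$. Each component has weight at least $M(\bar c_v-\varepsilon)$. So (3) gives $o_{v,j}(f)\ge M(\bar c_v-\varepsilon)$ for every $j$. By 2.1.1,
$$o_{v,0}(f)\ge M(\bar c_v-2\varepsilon).$$

Now expand $f$ in a $K'$-basis of the whole tensor product, and take a nonzero coefficient in $R_M$. It satisfies this last bound at every $v\in S$. From (2) we get $\sum_v(\bar c_v-2\varepsilon)\le H$. Letting $\varepsilon\to0$ proves the proposition. □

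## 4. General proof

### 4.1. Successive minima

Suppose that 0.2 fails for some $\varepsilon>0$. For each pair $\iota$ consisting of a finite set of proper subspaces and an integer $c\ge1$, choose a counterexample $P_\iota$. Order the pairs by inclusion and size, and take an ultrafilter containing all final segments. Put
$$T_\iota=h(P_\iota)+\frac c{n+\varepsilon}.$$
Then $T\to\infty$, and the vector $P\in(K^*)^n$ satisfies no linear relation over $K$. The numbers
$$c_{v,i}=\min\Big(n+\varepsilon,\ \lim\frac{v(L_{v,i}(P))-v(P)}T\Big)$$
are nonnegative, and their sum is at least $n+\varepsilon$.

Give $L_{v,i}$ the weight $c_{v,i}$. The space of linear forms over $K$ then has slope greater than $1$. Let $V$ be a nonzero $K$-subspace of maximal slope $\mu>1$. The space $V\otimes K'$ is semistable. Indeed, the degree of a subspace is determined by ranks of matrices, so a $K'$-subspace has the same slope as almost all of the $K$-subspaces which represent it.

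Choose a $K$-basis of $V$ and, for each $v\in S$, an adapted basis of $V\otimes C_v$. From now on, $n$, $L_{v,i}$ and $c_{v,i}$ refer to $V$. Put $\mu_v=\frac1n\sum_ic_{v,i}$, so that $\mu=\sum_v\mu_v$.

For each $\iota$, let $\mathcal E$ be the vector bundle on the curve with generic fibre $K^n$ and with stalks
$$\mathcal E_v=\mathcal O_v^n\quad(v\notin S),\qquad\mathcal E_v=\{X:v(L_{v,i}(X))\ge\lfloor c_{v,i}T\rfloor\text{ for all }i\}\quad(v\in S).$$
Its degree is $-n\mu T+O(1)$. Evaluating the chosen basis of $V$ at $P$ gives a nonzero vector. This vector spans a line subbundle of degree at least
$$\sum_vv(P)-o(T)\ge-T-o(T).$$

Fix a place $\infty\notin S$, and let $\mathsf g$ be the genus of the curve. Let $e_i$ be the least integer $e$ such that the sections of $\mathcal E(e\infty)$ span a $K$-space of dimension at least $i$. Choose $K$-independent vectors $P_i\in H^0(\mathcal E(e_i\infty))$.

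Passing from $e-1$ to $e$ increases $h^0(\mathcal E(e\infty))$ by at most $\#\{i:e_i\le e\}$. So Riemann–Roch gives $\sum e_i\le-\deg\mathcal E+n\mathsf g$. The line subbundle above gives $e_1\le T+o(T)$. The $e_i$ are bounded below, since $c_{v,i}\ge0$. The limits $d_i=\lim e_i/T$ therefore satisfy
$$0\le d_1\le\dots\le d_n,\qquad d_1\le1<\mu,\qquad\frac1n\sum d_i\le\mu.\tag{4}$$

Let $j$ be the largest index with $d_j=d_1$, and put $\Pi=P_1\wedge\dots\wedge P_j$.

### 4.2. A differential equation for the approximations

**4.2.1. Proposition.** *The ratios of the coordinates of $\Pi$ are differentially algebraic over $K'$.*

The use of auxiliary differential polynomials which vanish on good approximations goes back to Osgood and Schmidt [9]. We construct ours by the law of large numbers, as in Roth's method and in [3].

*Proof.* There is nothing to prove if $j=n$. Otherwise, choose $\eta>0$ with
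$$|S|\eta<(d_{j+1}-d_1)/n .$$
Let $N$ be a large integer, independent of $\iota$, and put $\ell=N^5$. For a ring $A$, write
$$A_N=A[t_1,\dots,t_N]/(t_1^\ell,\dots,t_N^\ell).$$
If $A$ is a differential $\mathbb Q$-algebra, the Taylor maps
$$\theta_a(f)=\sum_{r<\ell}D^rf\,\frac{t_a^r}{r!}\qquad(1\le a\le N)$$
are ring homomorphisms $A\to A_N$. We apply them to vectors coordinate by coordinate.

*Construction of multilinear forms.* The $N$-linear forms $Q$ on $K_N^n$, with values in $K_N$, form a $K$-space of dimension $n^N\ell^N$. Let $(g_{v,i})_i$ be the basis of $C_v^n$ dual to $(L_{v,i})_i$. Let $\mathcal Q$ be the subspace defined by the conditions, for all $v\in S$,
$$Q(\theta_1g_{v,i_1},\dots,\theta_Ng_{v,i_N})=0\quad\text{whenever}\quad\sum_ac_{v,i_a}<N(\mu_v-\eta).\tag{5}$$

By Hoeffding's inequality, these conditions concern $O(e^{-\gamma N}n^N)$ tuples, for some $\gamma>0$. Each tuple gives $\ell^N$ equations. Their coefficients are products of $N$ derivatives, of order less than $\ell$, of coordinates of the $g_{v,i}$.

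These coordinates lie in a finitely generated $K$-algebra stable under $D$: take generators of the field $C_v$ which include them, and invert a common denominator of the derivatives of the generators. The products in question have degree $O(N\ell)$ in this algebra. So they span a $K$-space of dimension $N^{O(1)}$. Consequently,
$$\frac{\dim_K\mathcal Q}{n^N\ell^N}\longrightarrow1\qquad(N\to\infty).\tag{6}$$

*Vanishing.* Every $Q\in\mathcal Q$ satisfies
$$Q(\theta_1P_{i_1},\dots,\theta_NP_{i_N})=0\quad\text{whenever}\quad\sum_ad_{i_a}<N(\mu-|S|\eta).\tag{7}$$
To see this, let $f\in K^*$ be a coefficient of the left side. For $v\in S$, expand each argument by the formula $\theta_aX=\sum_i\theta_a(L_{v,i}(X))\,\theta_ag_{v,i}$. Then (5) gives $v(f)\ge N(\mu_v-\eta)T-o(T)$. Outside $S$, the poles of $f$ have total order at most $T\sum_ad_{i_a}+o(T)$. The product formula forces $f=0$.

*A deformation.* Suppose that some ratio $z$ of coordinates of $\Pi$ is differentially transcendental over $K'$. Let $G$ be the differential field generated over $K'$ by the coordinates of $P_1,\dots,P_n$.

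The module of Kähler differentials $\Omega_{G/K'}$ is a finitely generated module over the Euclidean ring $G[D]$ of differential operators [4]. Its quotient by its torsion submodule is free, and $dz$ is not a torsion element. So there is a $G[D]$-linear map $\Omega_{G/K'}\to G[D]$ which does not kill $dz$.

Equivalently, there is a $K'$-derivation $\delta:G\to G\{\tau\}$ which commutes with $D$, takes values linear in $\tau$ and its derivatives, and satisfies $\delta z\ne0$.

Since $\delta\Pi$ is not proportional to $\Pi$, there are $p\le j$ and $r\ge0$ such that the coefficient $u\in G^n$ of $D^r\tau$ in $\delta P_p$ lies outside the span of $P_1,\dots,P_j$. For some $p'>j$, replacing $P_{p'}$ by $u$ then gives a new basis $(\tilde P_i)$ of $G^n$. Put $\tilde d_{p'}=d_p$, and $\tilde d_i=d_i$ for $i\ne p'$. By (4) and the choice of $\eta$,
$$\frac1n\sum\tilde d_i<\mu-|S|\eta.\tag{8}$$

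We claim that there is a nonzero $\Delta\in\mathbb Z[t_1,\dots,t_N]$, of degree $O(N^4)$, such that every $Q\in\mathcal Q$ satisfies
$$\Delta\cdot Q(\theta_1\tilde P_{i_1},\dots,\theta_N\tilde P_{i_N})=0\quad\text{whenever}\quad\sum_a\tilde d_{i_a}<N(\mu-|S|\eta).\tag{9}$$

Let $\delta_a$ be the derivation of $G\{\tau_1,\dots,\tau_N\}$ which acts on $G$ as $\delta$ with $\tau=\tau_a$, and which kills all the $D^i\tau_b$. It commutes with $D$. We let it kill the $t_b$, so that it commutes with the $\theta_b$.

We need a bound on orders. Let $G_e$ be the field generated over $K'$ by the derivatives of order at most $e$ of the coordinates of the $P_i$. Choose $\rho$ such that $\delta$ sends these coordinates into $\sum_{i\le\rho}G_\rho D^i\tau$. Then
$$\delta G_e\subset\sum_{i\le e+\rho}G_{e+\rho}D^i\tau .$$
So applying distinct derivations $\delta_a$ in succession to one of the $P_i$ gives an expression which is multilinear in the corresponding $\tau_a$, and of order less than $m=\rho N+1$ in each.

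Take a tuple as in (9), and put $I=\{a:i_a=p'\}$. Replace $p'$ by $p$ in the tuple, so that (7) applies. Apply successively the $\delta_a$, $a\in I$, to the identity (7). By Leibniz's rule, the result is a sum over all ways of distributing these derivations among the $N$ arguments of $Q$. It is a polynomial identity in the indeterminates $D^i\tau_a$, with coefficients in $G_N$.

Put $\pi_a(t)=\prod_{b\ne a}(t-t_b)^m$ and
$$\psi_a(t)=\frac{(t-t_a)^r}{r!}\Big(\pi_a(t_a)^m-\big(\pi_a(t_a)-\pi_a(t)\big)^m\Big).$$
Substitute $\psi_a^{(i)}(0)$ for $D^i\tau_a$, for every $i$. By Taylor's formula, $\theta_b(D^i\tau_a)$ becomes $\psi_a^{(i)}(t_b)$. For $i<m$ this is zero, unless $b=a$ and $i=r$, in which case it is $\pi_a(t_a)^m$.

The only surviving term is the one in which each $\delta_a$ acts on the $a$-th argument. In that term, $\theta_a(\delta_aP_p)$ becomes $\pi_a(t_a)^m\theta_au$. This proves (9), with $\Delta=\prod_{a=1}^N\pi_a(t_a)^m$.

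*Counting dimensions.* Let $t^\beta$ be the lexicographically leading monomial of $\Delta$. The products $t^\alpha\Delta$ with $\alpha_a+\beta_a<\ell$ for all $a$ are linearly independent in $G_N$. So the kernel of multiplication by $\Delta$ has dimension at most
$$\ell^N-\prod_a(\ell-\beta_a)\le\ell^{N-1}\deg\Delta=O(\ell^N/N).$$

For each $a$, the $\theta_a\tilde P_i$ form a basis of $G_N^n$. An element of $\mathcal Q\otimes_KG$ is therefore determined by its $n^N$ values on the tuples $(\theta_1\tilde P_{i_1},\dots,\theta_N\tilde P_{i_N})$. By (8) and the law of large numbers, the proportion of tuples to which (9) applies tends to $1$. Hence $\dim_K\mathcal Q/(n^N\ell^N)$ tends to $0$. This contradicts (6). □

### 4.3. End of the proof

It remains to compare the Wronskian bound of Section 3 with the slope of an exterior power. (A comparison of this kind is made for $p$-adic analytic functions in [8, §4.1].)

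For $v\in S$, put $w_v=\lim v(\Pi)/T\ge0$. Outside $S$, the vector $\Pi$ has a pole only at $\infty$, of order at most $e_1+\dots+e_j$. Thus the $w_v$ and $H=\lim h(\Pi)/T$ are finite, and
$$H+\sum_{v\in S}w_v\le jd_1.\tag{10}$$

Evaluation at $\Pi$ identifies the span $W$ of its coordinates with a nonzero quotient of $\bigwedge^j(V\otimes K')$. By 2.3.1, this quotient has slope at least $j\mu$.

For $I\subset\{1,\dots,n\}$ of cardinality $j$, the image of $\bigwedge_{i\in I}L_{v,i}$ is $\det(L_{v,i}(P_a))_{i\in I,\,a\le j}$. Its valuation is at least $T\sum_{i\in I}c_{v,i}-O(1)$. For each $v$, choose among these images a basis of $W\otimes C'_v$ adapted to the quotient filtration.

By 4.2.1, we may apply Proposition 3.0.1 to these bases. It gives
$$j\mu-\sum_{v\in S}w_v\le H .$$
Together with (10), this yields $\mu\le d_1$, contrary to (4). Theorem 0.2 is proved. □

## References

[1] A. Buium, *Differential function fields and moduli of algebraic varieties*, Lecture Notes in Math. 1226, Springer, 1986.

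[2] D. V. Chudnovsky and G. V. Chudnovsky, *Rational approximations to solutions of linear differential equations*, Proc. Nat. Acad. Sci. USA 80 (1983), 5158–5162.

[3] G. Faltings and G. Wüstholz, *Diophantine approximations on projective spaces*, Invent. Math. 116 (1994), 109–138.

[4] J. Johnson, *Kähler differentials and differential algebra*, Ann. of Math. 89 (1969), 92–98.

[5] E. R. Kolchin, *Rational approximation to solutions of algebraic differential equations*, Proc. Amer. Math. Soc. 10 (1959), 238–244.

[6] Yu. V. Nesterenko, *Modular functions and transcendence questions*, Sb. Math. 187 (1996), 1319–1348.

[7] C. F. Osgood, *Sometimes effective Thue–Siegel–Roth–Schmidt–Nevanlinna bounds, or better*, J. Number Theory 21 (1985), 347–389.

[8] B. Perrin-Riou, *Représentations p-adiques et normes universelles, I. Le cas cristallin*, J. Amer. Math. Soc. 13 (2000), 533–551.

[9] W. M. Schmidt, *On Osgood's effective Thue theorem for algebraic functions*, Comm. Pure Appl. Math. 29 (1976).

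[10] A. B. Shidlovskii, *Transcendental numbers*, de Gruyter, 1989.

[11] N. Steinmetz, *Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes*, J. reine angew. Math. 368 (1986), 134–141.

[12] B. Totaro, *Tensor products in p-adic Hodge theory*, Duke Math. J. 83 (1996), 79–104.

[13] S. Uchiyama, *Rational approximations to algebraic functions*, J. Fac. Sci. Hokkaido Univ. 15 (1961), 173–192.

[14] H. Umemura, *Birational automorphism groups and differential equations*, Nagoya Math. J. 119 (1990), 1–80.

[15] J. T.-Y. Wang, *An effective Schmidt's subspace theorem over function fields*, Math. Z. 246 (2004), 811–844.
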